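\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\def\G{\Gamma}
\def\K{\mathbf{K}}
\def\Z{\mathbb{Z}}
\def\B{\mathcal{B}}
\def\L{\mathcal{L}}
\def\P{\mathcal{P}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cdc}{B}
\DeclareMathOperator{\cay}{Cay}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\title{Stability of sparse random Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
A graph $\G$ is stable if every automorphism of $\G\times\K_2$ comes from the two factors. Let $R$ be any group of order $n$, and form a Cayley graph $\G$ on $R$ by choosing each pair $\{x,x^{-1}\}$ with probability $p$. We prove that if $C\log n/n\le p\le 1/2$, then with probability tending to $1$ the graph $\G$ is stable and has only the automorphisms common to all Cayley graphs on $R$. The lower bound on $p$ is best possible up to the absolute constant $C$. Thus the conjecture of Babai, Godsil, Imrich and Lov\'asz on automorphism groups, and the conjecture of Xia on stability, hold already at logarithmic valency. For $p\ge(\log n)^{100}/n$ the proof does not use the classification of finite simple groups.
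\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The \emph{canonical double cover} $\cdc(\G)=\G\times\K_2$ of a finite simple graph $\G$ has vertices $(v,i)$, where $v$ is a vertex of $\G$ and $i\in\Z_2$, and $(u,0)$ is joined to $(v,1)$ whenever $u$ is joined to $v$. The group $\aut(\G)\times\Z_2$ acts on it in the obvious way. Following Maru\v{s}i\v{c} et al.~\cite{MSZ}, the graph $\G$ is called \emph{stable} if this is the whole of $\aut(\cdc(\G))$.

Wilson~\cite{W} proposed lists of the unstable members of four families of highly symmetric graphs. His lists have been confirmed for the generalized Petersen graphs~\cite{QXZ}, the toroidal grids~\cite{WM} and the Rose Window graphs~\cite{AKK}. In these families instability requires special relations among the parameters. It is natural to ask whether instability is equally exceptional for sparse graphs built from an arbitrary group. We show that it is, as soon as the valency is at least a constant multiple of the logarithm of the order.

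For a group $R$ and a set $S=S^{-1}\subseteq R\setminus\{1\}$, the Cayley graph $\cay(R,S)$ has vertex set $R$ and edges $\{x,sx\}$, where $x\in R$ and $s\in S$.

\begin{defi}
The \emph{random Cayley graph} $\cay(R,p)$ is the graph $\cay(R,S)$ in which each set $\{x,x^{-1}\}$, $x\ne1$, is included in $S$ independently with probability $p$. We denote by $A(R)$ the group of permutations of $R$ that are automorphisms of every Cayley graph on $R$.
\end{defi}

The group $A(R)$ consists of the right translations only, unless $R$ is abelian of exponent greater than $2$ or generalized dicyclic (see Proposition~\ref{colour}). Babai, Godsil, Imrich and Lov\'asz conjectured that, outside these two classes, almost all Cayley graphs on $R$ have no further automorphisms (see~\cite{BG}). This was proved by Xia and Zheng~\cite{XZ}, after Morris and Spiga~\cite{MS} had settled the directed version. Both proofs use the classification of finite simple groups (CFSG). The two exceptional classes were treated in~\cite{DSV,MSV}. For stability, Xia made the following conjecture.

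\begin{conj}[see \cite{XZZ}]\label{conj}
The proportion of stable graphs among the Cayley graphs on a group of order $n$ tends to $1$ as $n\to\infty$.
\end{conj}

Xia, Zhang and Zheng~\cite{XZZ} proved it for abelian groups, and Bychawski et al.~\cite{BHMV} proved that almost all graphs are stable. All these results concern the density $p=1/2$, where the valency is about $n/2$. Our main result covers every group and every density down to that of the Alon--Roichman theorem~\cite{AR}.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $R$ be a group of sufficiently large order $n$, let $C\log n/n\le p\le1/2$, and let $\G=\cay(R,p)$. Then, with probability at least $1-1/n$,
$$
\aut(\cdc(\G))=A(R)\times\Z_2 .
$$
In particular, $\G$ is then stable and $\aut(\G)=A(R)$.
\end{thm}

The range of $p$ is best possible up to the value of $C$. Indeed, if $R=\Z_2^r$ and $pn\le(1-\varepsilon)\log_2n$, then with probability tending to $1$ the set $S$ has fewer than $r$ elements, so $\G$ is disconnected and unstable. We do not determine the best constant, and for particular groups a smaller density may suffice. The special case $p=1/2$ contains Conjecture~\ref{conj} for simple graphs, and the qualitative form of the results of~\cite{DSV,MSV,XZ}.

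Put $k=pn$. The proof is divided into three cases:
\begin{enumerate}[{\rm (i)}]
\item $k\ge n^{0.6}$;
\item $(\log n)^{100}\le k\le n^{0.6}$;
\item $C\log n\le k\le(\log n)^{100}$.
\end{enumerate}
In Section~\ref{sec:cdc} we show that any additional symmetry must mix a positive proportion of the generators. In each case we then use this to predict many generators from the remaining ones, which is unlikely to be possible for a random set. CFSG is needed only in case (iii).

Three ideas are borrowed. The use of matrix concentration for random Cayley graphs goes back to Landau and Russell~\cite{LR}. Describing an automorphism on a small random set of vertices is in the spirit of Babai~\cite{B}. Passing to a minimal overgroup and its normal core, as we do in case (iii), is the starting point of~\cite{MS}.

\section{Preliminaries}\label{sec:known}
Groups are finite and act on the right. Logarithms are to base $2$, and the constants implied by $O(\cdot)$ are absolute. An \emph{arc} is an ordered pair of adjacent vertices. For $\Delta\subseteq\{1,\ldots,t\}$ we regard $\alt(\Delta)$ as a subgroup of $\sym(t)$. The largest normal $q$-subgroup of $H$ is denoted by $O_q(H)$.

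\begin{prop}[{\rm \cite{BDS}, see also \cite{LdS}}]\label{colour}
The stabilizer of $1$ in $A(R)$ has order at most $8$. It is trivial unless $R$ is abelian of exponent greater than $2$ or generalized dicyclic.
\end{prop}

\begin{prop}[{\rm \cite{T}}]\label{tropp}
Let $Z_1,Z_2,\ldots$ be finitely many independent random Hermitian matrices of order $D$ and of norm at most $L$, with sum $Z$.
\begin{enumerate}[{\rm (i)}]
\item If each $Z_i$ is positive semidefinite and $\mathbb{E}Z\ge\mu I$, then the least eigenvalue of $Z$ exceeds $\mu/2$ with probability at least $1-D\exp(-\mu/8L)$.
\item If $\mathbb{E}Z_i=0$ for each $i$ and $\|\sum_i\mathbb{E}Z_i^2\|\le v$, then $\|Z\|\ge t$ with probability at most $2D\exp(-t^2/(2v+2Lt/3))$.
\end{enumerate}
\end{prop}

The rest of this section is needed only in case (iii).

\begin{prop}\label{cfsg}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
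\item {\rm \cite{LPS}} A group $H$ has $O(|H|^{3/2})$ maximal subgroups. Hence it has at most $|H|^{O(\log j)}$ subgroups of index at most $j$.
\item {\rm \cite{PS}} There are at most $h^{O(\log h)}$ conjugacy classes of primitive subgroups of $\sym(h)$.
\item {\rm \cite{Z}} If $O_q(H)=1$, then some three Sylow $q$-subgroups of $H$ intersect trivially. Hence $|H|\le|H:P|^3$ for a Sylow $q$-subgroup $P$.
\item {\rm \cite{LS}} If a simple group $T$ of Lie type has a proper subgroup of index $j$, then $\log|T|=O(\log^2j)$ and $\log|T|=O(\mathrm{rank}(T)\log j)$.
\item {\rm \cite{Co}} Let $H\le\GL_a(f)$, where $a\ge71$, $f$ is a power of the prime $q$, and $O_q(H)=1$. Then $H$ has a subgroup of index at most $a^4(a+2)!$ which is the product of an abelian normal subgroup and of components of Lie type in characteristic $q$.
\item {\rm \cite[Theorem~5.2A]{DM}} For fixed $b$ and large $t$, every subgroup of index at most $t^b$ in $\alt(t)$ contains $\alt(\Delta)$ for some $\Delta$ with $|\Delta|\ge t-b-1$.
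\end{enumerate}
\end{prop}

\begin{lem}\label{product}
Let $H$ have index $j$ in $P_1\times\cdots\times P_r$. Then there are subgroups $D_i\le P_i$ such that $\prod_i|P_i:D_i|\le j^2$ and $[D_i,D_i]\le H$ for every $i$.
\end{lem}
\begin{proof}
Let $U_i$ and $V_i$ be the projections to $P_i$ of $H\cap(P_1\cdots P_i)$ and $H\cap(P_i\cdots P_r)$, respectively. Then $\prod_i|U_i|=\prod_i|V_i|=|H|$ and $[U_i,V_i]\le H$. Take $D_i=U_i\cap V_i$.
\end{proof}

\begin{lem}\label{index}
There is an absolute constant $c>0$ for which the following hold.
\begin{enumerate}[{\rm (i)}]
\item If $t\ge5^6$ and $D\le\sym(t)$ contains no $\alt(\Delta)$ with $|\Delta|\ge t^{1/6}$, then $|D|\le t^{t/2}$.
\item Let $T$ be simple of Lie type and let $D<T$. If every composition factor of $D$ of Lie type has order at most $z$, where $\log z\le c\sqrt{\log|T|}$, then $|T:D|\ge|T|^c$.
\item A solvable subgroup of a non-abelian simple group $T$ has index at least $|T|^c$.
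\end{enumerate}
\end{lem}
\begin{proof}
(i): The maximal sets $\Delta$ with $|\Delta|\ge3$ and $\alt(\Delta)\le D$ are pairwise disjoint, and $D$ permutes them. Suppose that they cover $w$ points. The pointwise stabilizer $D_0$ of these points has index at most $t^{w/3}t^{w/6}$ in $D$. It contains no $3$-cycle, so by Bochert's argument (see the proof of \cite[Theorem~3.3B]{DM}) it has a base of size at most $(t-w)/2$. Thus $|D_0|\le t^{(t-w)/2}$.

(ii): For bounded rank, apply Proposition~\ref{cfsg}(iv). Otherwise $T$ is the central quotient of a classical group $\hat T\le\GL_a(f)$ of characteristic $q$, with $a$ large. Then $\log|T|\ge\frac13a^2\log f$, and the $q$-part of $|\hat T|$ is at most $|T|^{0.6}$. Let $\hat D$ be the preimage of $D$. The group $\hat D/O_q(\hat D)$ embeds in $\GL_a(f)$ through its action on the composition factors of the natural module. It has at most $a$ components, and its abelian normal subgroups have order at most $f^a$. By Proposition~\ref{cfsg}(v),
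$$
|D|\le|T|^{0.6}\,a^4(a+2)!\,f^az^a\le|T|^{0.7}
$$
when $a$ is large and $c$ is small.

(iii): This follows from (i) and (ii), after decreasing $c$ to allow for finitely many groups.
\end{proof}

\section{On the canonical double covers of Cayley graphs}\label{sec:cdc}
From now on $R$, $n$, $p$ and $S$ are as in Theorem~\ref{main}, and
$$
k=pn,\qquad d=|S|,\qquad\Sigma=\cdc(\cay(R,S)),\qquad E=A(R)\times\Z_2 .
$$
We take $C$ large, and then $n$ large.

\subsection{Labels and colours}
The vertex set of $\Sigma$ is the group $\hat R=R\times\Z_2$, whose identity we write as $1$. For $s\in R$ put $\hat s=(s,1)$, and for $U\subseteq R$ put $\hat U=\{\hat s:s\in U\}$ when $U\neq R$. An ordered pair of vertices from different biparts has the form $(y,\hat sy)$. We call $s$ its \emph{label} and $\{s,s^{-1}\}$ its \emph{colour}. The pair is an arc of $\Sigma$ exactly when $s\in S$.

The right translations by $\hat R$ preserve labels, and $E$ preserves colours. We say that a permutation \emph{recolours} a pair if it maps it to a pair of a different colour.

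\subsection{A spectral gap}
Let $L(x)$ be the matrix of left multiplication by $x$ on $\mathbb{C}^R$, and put $a_x=L(x)+L(x)^{-1}$. A permutation of $R$ lies in $A(R)$ if and only if its matrix commutes with every $a_x$. On the space of $n\times n$ matrices, with the Hilbert--Schmidt inner product, define
$$
D_x^\pm(Y)=a_xY\pm Ya_x,\qquad Q_x^\pm=(D_x^\pm)^2,\qquad Q^\pm=\frac1n\sum_{x\in R}Q_x^\pm .
$$
Each $D_x^\pm$ is self-adjoint, $0\le Q_x^\pm\le16$, and $\ker Q^\pm=\bigcap_x\ker D_x^\pm$. Taking $x=1$ shows that $\ker Q^+=0$.

\begin{lem}\label{gap}
Every non-zero eigenvalue of $Q^\pm$ is at least $2$.
\end{lem}
\begin{proof}
Decompose $L$ into irreducible unitary representations. The space of matrices then splits into invariant blocks, on each of which $L$ acts from the left as an irreducible representation $\varphi$ and from the right as an irreducible representation $\psi$. Let $e_\varphi$ be the degree of $\varphi$ and let $\nu_\varphi$ be its Frobenius--Schur indicator. The average of $\varphi(x^2)$ is the scalar $\nu_\varphi/e_\varphi$. If $\nu_\varphi=-1$, then $e_\varphi$ is even. On the block we have
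$$
Q^\pm=4+2\nu_\varphi/e_\varphi+2\nu_\psi/e_\psi\pm4(\Pi+\Theta),
$$
where $\Pi(Y)$ and $\Theta(Y)$ are the averages over $x$ of $\varphi(x)Y\psi(x)^{-1}$ and $\varphi(x)Y\psi(x)$, respectively.

The map $\Pi$ is the orthogonal projection onto the intertwiners. A non-zero intertwiner is an eigenvector of $\Theta$ with eigenvalue $\nu_\varphi/e_\varphi$. It is therefore an eigenvector of $Q^\pm$ with eigenvalue $0$ or $8+8\nu_\varphi/e_\varphi\ge4$.

Now consider the orthogonal complement of the intertwiners. If $\psi\not\cong\bar\varphi$, then $\Theta=0$ by the orthogonality relations, and $Q^\pm$ is a scalar which is at least $2$. If $\psi=\bar\varphi$, then the same relations give $\Theta(Y)=Y^{\mathsf T}/e_\varphi$. The eigenvalues of $Q^\pm$ then have the form $4+4(\nu_\varphi\pm1)/e_\varphi$. Such a number is at least $4$, or equals $4-4/e_\varphi$, or equals $4-8/e_\varphi$ with $e_\varphi$ even. In each case it is $0$ or at least $2$.
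\end{proof}

\subsection{Typical connection sets}
We call $S$ \emph{typical} if the following conditions hold.
\begin{enumerate}[{\rm (T1)}]
\item $k/2\le d\le2k$.
\item On the orthogonal complement of the constants, the adjacency matrix of $\cay(R,S)$ has norm at most $11\sqrt{k\log n}$.
\item For both signs, $\sum_{s\in S}Q_s^\pm\ge0.9k$ on $(\ker Q^\pm)^\perp$.
\end{enumerate}

\begin{lem}\label{typical}
The set $S$ is typical with probability at least $1-n^{-2}$.
\end{lem}
\begin{proof}
Each quantity above is a sum of independent terms, one for each colour. Condition (T1) follows from Chernoff's inequality. The expected adjacency matrix has norm $p$ on the complement of the constants, so (T2) follows from Proposition~\ref{tropp}(ii) with $L=2$, $v=4k$ and $t=10\sqrt{k\log n}$. By Lemma~\ref{gap}, the expectation of the sum in (T3) is $kQ^\pm-pQ_1^\pm\ge2k-16$ on $(\ker Q^\pm)^\perp$. Now apply Proposition~\ref{tropp}(i) with $L=32$ and $D\le n^2$.
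\end{proof}

For typical $S$ the bound in (T2) is at most $d/2$. So the second largest eigenvalue of $\Sigma$ is at most $d/2$, and
\begin{equation}\label{eq:expand}
\text{at least $d|U|/4$ arcs leave every set $U$ of at most $n$ vertices of $\Sigma$.}
\end{equation}
In particular $\Sigma$ is connected, and $\aut(\Sigma)$ preserves its bipartition.

\subsection{Mobile elements}
Let $G\ge E$ be a permutation group on $\hat R$ that preserves the bipartition. We call $s\in R$ \emph{mobile} for $G$ if the orbit of $\hat s$ under the stabilizer $G_1$ is not contained in $\{\hat s,\hat s^{-1}\}$.

\begin{lem}\label{mobile}
Suppose that $G\ne E$.
\begin{enumerate}[{\rm (i)}]
\item At least $n/16$ elements of $R$ are mobile.
\item If $S$ is typical, then at least $k/40$ elements of $S$ are mobile.
\item Let $s$ be mobile. A uniformly random element of $G$ recolours any given pair with label $s$ with probability at least $1/3$. The same holds for a uniformly random element of $G_1$ and the pair $(1,\hat s)$.
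\end{enumerate}
\end{lem}
\begin{proof}
Some element of $G\setminus E$ fixes both biparts. Let $P$ and $P'$ be the permutation matrices that it induces on them. If neither $s$ nor $s^{-1}$ is mobile, then $G$ preserves the set of pairs of colour $\{s,s^{-1}\}$. Hence $P'a_s=a_sP$, and transposing gives $Pa_s=a_sP'$. Thus
$$
D_s^-(P+P')=0\quad\text{and}\quad D_s^+(P-P')=0 .
$$
If (ii) fails, these equations hold for all but at most $k/20$ elements $s\in S$. Deleting that many terms from the sum in (T3) leaves an operator which is at least $0.9k-16k/20>0$ on $(\ker Q^\pm)^\perp$. Therefore $P+P'\in\ker Q^-$ and $P-P'\in\ker Q^+=0$. So $P=P'$ commutes with every $a_x$, and our element lies in $E$, a contradiction. The same argument, applied to $\sum_{x\in R}Q_x^\pm\ge2n$, proves (i).

In (iii), the label of the image is uniformly distributed on the set of $x$ with $\hat x$ in the $G_1$-orbit of $\hat s$. At most two of these elements, and not all of them, lie in $\{s,s^{-1}\}$.
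\end{proof}

\subsection{Predictors}
A \emph{predictor of size $M$} is a function $F$ that assigns to each inverse-closed set $S_0\subseteq R$ a set $F(S_0)$ of at most $M$ elements of $R$. When we define a predictor by a rule, it is understood that $F(S_0)=\emptyset$ whenever the rule produces more than $M$ elements. We say that $F$ \emph{predicts $\tau$ colours} if $S$ contains $\tau$ colours, with union $S_1$, each of which meets $F(S\setminus S_1)$.

\begin{lem}\label{predict}
A fixed predictor of size $M$ predicts $\tau$ colours with probability at most $(6Mp/\tau)^\tau$.
\end{lem}
\begin{proof}
Given $S_0=S\setminus S_1$, there are at most $(3M/\tau)^\tau$ choices for $S_1$. For each of them,
$$
\Pr(S=S_0\cup S_1)=\Big(\frac p{1-p}\Big)^\tau\Pr(S=S_0)\le(2p)^\tau\Pr(S=S_0).
$$
Now sum over $S_0$.
\end{proof}

By Lemma~\ref{typical}, it remains to show in each of the three cases that the event
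\begin{equation}\label{eq:bad}
S\text{ is typical and }\aut(\Sigma)\ne E
\end{equation}
has probability $O(n^{-2})$.

\section{Proof of Theorem~\ref{main} in case (i)}\label{sec:proof1}
Let $k\ge n^{0.6}$ and assume \eqref{eq:bad}. Choose $g\in\aut(\Sigma)$ uniformly at random, and let $W$ contain each vertex independently with probability $n^{-1/2}$.

Let $s\in R$ be mobile for $\aut(\Sigma)$. The $n$ pairs $((x,0),(sx,1))$, $x\in R$, are disjoint, so they lie in $W$ independently, each with probability $1/n$. If $g$ recolours a proportion $f$ of them, then $W$ contains a recoloured one with probability at least $1-\exp(-f)\ge f/2$. By Lemma~\ref{mobile}, the expected number of labels of recoloured pairs in $W$ is therefore at least $n/96$. Since $|W|\le n^{0.55}$ with probability $1-o(1)$, we can fix $g$ and $W$ such that $|W|\le n^{0.55}$ and there are at least $n/100$ such labels.

Define a graph on the set of colours by joining the colour of each recoloured pair in $W$ to the colour of its image. This graph depends only on $W$ and on the restriction of $g$ to $W$, and it has at least $n/200$ non-isolated vertices. Since $g\in\aut(\Sigma)$, the set $S$ contains all or none of the colours in each component.

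For a fixed component with $a\ge2$ colours, this has probability at most $(1-p)^{a/2}$. Indeed, the probability is $(1-p)^{a-1}$ if the colour $\{1\}$ is in the component, and otherwise it is
$$
p^a+(1-p)^a\le\big(1-2p(1-p)\big)^{a/2}\le(1-p)^{a/2}.
$$
So a fixed graph of this kind is compatible with $S$ with probability at most $\exp(-k/400)$. There are $2^{O(n^{0.55}\log n)}=2^{o(k)}$ choices for $W$ and the restriction of $g$. Hence \eqref{eq:bad} has probability at most $n^{-2}$.

\section{Proof of Theorem~\ref{main} in case (ii)}\label{sec:proof2}
At these densities a set of vertices on which we can afford to specify an automorphism spans too few edges. Instead, we locate further vertices approximately, by means of walks to the specified ones. We work under the following assumptions.

\begin{hypo}\label{hypo1}
$(\log n)^{100}\le k\le n^{0.6}$ and \eqref{eq:bad} holds. Furthermore,
\begin{quote}
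$g\in\aut(\Sigma)$ recolours at least a proportion $1/240$ of the arcs,\\[1ex]
$\ell$ is the least integer with $|S^\ell|\ge nk^{-1.6}$,\\[1ex]
$B=\hat S^\ell$ and $b=|B|=|S^\ell|$,\\[1ex]
$j=1$ if $b\le nk^{-1.1}$, and $j=2$ otherwise.
\end{quote}
\end{hypo}

Such an element $g$ exists by Lemma~\ref{mobile} and (T1). For a function $f$ on $R$, condition (T2) gives
\begin{equation}\label{eq:norm}
\|1_S*f\|_2^2\le121k\log n\,\|f\|_2^2+d^2\|f\|_1^2/n .
\end{equation}
Applying this to $f=1_U$, together with the Cauchy--Schwarz inequality, we get $|SU|\ge2|U|$ whenever $|U|\le n/4$. Thus $1\le\ell\le\log n$ and $b\le2nk^{-0.6}$.

Note that $B=B^{-1}$, and that $By$ is the set of ends of the walks of length $\ell$ from $y$. Hence $(By)^g=By^g$. For each $y$ and each $x\in By$, fix one walk of length $\ell$ from $y$ to $x$.

A \emph{configuration} is a tuple $(z,y,x_1,\ldots,x_j)$ in which $(z,y)$ is an arc and $x_i\in By$ for each $i$. There are $2ndb^j$ configurations. The \emph{target} of a configuration is the label of $(z^g,y^g)$. The configuration \emph{uses} the colour of $(z,y)$, the colours on the fixed walks from $y$ to the $x_i$, and the colours on the images of these walks under $g$. So it uses at most $4\ell+1$ colours. We call it \emph{good} if it does not use the colour of its target, and
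$$
|Bx_1\cap\cdots\cap Bx_j|\le nk^{-1.05}.
$$

\begin{lem}\label{L1}
Assuming Hypothesis~\ref{hypo1}, the proportion of good configurations is at least $1/240-o(1)$.
\end{lem}
\begin{proof}
Choose a configuration uniformly at random. The arc $(z,y)$ is recoloured with probability at least $1/240$. Given $y$ and the $x_i$, the target is uniformly distributed on $S$. So its colour occurs on the walks or their images with probability at most $8\ell/d=o(1)$.

The condition on the intersection always holds if $j=1$. Let $j=2$, and put $b'=|S^{\ell-1}|<nk^{-1.6}$. The mean of $|Bx_1\cap Bx_2|$ is $\|1_{S^\ell}*1_{S^\ell}\|_2^2/b^2$. We have $1_{S^\ell}*1_{S^\ell}\le1_S*f$, where $f=1_{S^{\ell-1}}*1_{S^\ell}$ satisfies $\|f\|_1=b'b$ and $\|f\|_2^2\le b'^2b$. By \eqref{eq:norm} and $b>nk^{-1.1}$, the mean is at most
$$
121k\log n\cdot b'^2/b+d^2b'^2/n=O(nk^{-1.1}\log n)=o(nk^{-1.05}).
$$
Markov's inequality completes the proof.
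\end{proof}

Given sets of vertices $W_0,\ldots,W_j$, we say that a configuration is \emph{present} if $z\in W_0$ and $x_i\in W_i$ for each $i$.

\begin{lem}\label{L2}
Assuming Hypothesis~\ref{hypo1}, there are sets $W_0,\ldots,W_j$, each of size at most $k^{0.81}$, such that at most $k^{1.01}$ configurations are present, and the good ones among them have at least $d/2000$ distinct targets.
\end{lem}
\begin{proof}
Define $\rho$ by $2nb^j\rho^{j+1}=1/2$, and put each vertex in each $W_i$ independently with probability $\rho$. The bounds on $b$ and the choice of $j$ give $\rho b=o(1)$ and $2n\rho\le k^{0.8}$. The expected number of present configurations is $d/2$. By Markov's inequality, the two upper bounds in the lemma hold with probability $1-o(1)$.

Condition on $(z,y,x_1,\ldots,x_j)$ being present. We estimate the expected number of other present configurations $(z',y',x_1',\ldots,x_j')$ with the same target. The arcs whose images have a given label form a permutation of the vertices, so each of $z'$ and $y'$ determines the other.
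\begin{itemize}
\item Those with $z'=z$ contribute at most $(1+\rho b)^j-1=o(1)$.
\item Those with $z'\ne z$ and $x_i'=x_i$ for some $i$ have $y'\in Bx_i$. They contribute at most $j\rho b(1+\rho b)^{j-1}=o(1)$.
\item The remaining ones contribute at most $2nb^j\rho^{j+1}=1/2$.
\end{itemize}
So there is no other such configuration with probability at least $1/2-o(1)$. By Lemma~\ref{L1}, the expected number of distinct targets of good present configurations is at least $d/1000$. This number never exceeds $d$, so it is at least $d/2000$ with probability at least $1/2000$.
\end{proof}

We can now finish case (ii). For each of at least $d/4000$ colours, choose a good present configuration whose target has this colour. Draw an arrow from each of these colours to those of them that its configuration uses. The resulting digraph has no loops and has out-valency at most $4\ell+1$. It therefore has an independent set of size at least $d/(4000(8\ell+3))$, which exceeds $\tau:=\lceil k^{0.98}\rceil$. Let $S_1$ be the union of $\tau$ colours from this independent set.

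Define a predictor $F$ of size $nk^{-0.04}$ as follows. Given $S_0$, put $B_0=\hat S_0^\ell$. Consider all tuples $(z,y,x_1,\ldots,x_j)$ with $z\in W_0$, $y\in\hat S_0z$ and $x_i\in W_i\cap B_0y$, for which the set
$$
I=B_0x_1^g\cap\cdots\cap B_0x_j^g
$$
has at most $nk^{-1.05}$ elements. Let $F(S_0)$ consist of the labels of the pairs $(z^g,y')$, $y'\in I$, over all these tuples.

Take $S_0=S\setminus S_1$. Each tuple considered is a present configuration, so the rule produces at most $k^{1.01}\cdot nk^{-1.05}$ elements, as required. The configuration chosen for a colour in $S_1$ uses only colours in $S_0$. It is therefore one of the tuples considered, and it has $y^g\in I$. Thus $F$ predicts $\tau$ colours.

The predictor $F$ depends only on $\ell$, $j$, the sets $W_i$ and the restriction of $g$ to these sets. So it belongs to a family of $2^{O(k^{0.81}\log n)}$ predictors that does not depend on $S$. By Lemma~\ref{predict}, the probability of \eqref{eq:bad} is at most
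$$
2^{O(k^{0.81}\log n)}\big(6k^{0.96}/\tau\big)^\tau\le n^{-2}.
$$

\section{Proof of Theorem~\ref{main} in case (iii)}\label{sec:proof3}
We begin with a lemma on groups acting on expanders of small valency. It involves no randomness.

\begin{lem}\label{L3}
There is an absolute constant $C_1$ such that the following holds for large $m$. Let $\Lambda$ be a $d$-regular multigraph on $m$ vertices, possibly with loops, where $d\le(\log m)^{120}$. Suppose that at least $d|U|/4$ arcs leave every set $U$ of at most $m/2$ vertices. Let $H$ be a transitive group of permutations of the vertices that preserves $\Lambda$. If $N$ is a non-abelian minimal normal subgroup of $H$ with at most $d^4$ orbits, then $|N|\le m^{C_1}$.
\end{lem}
\begin{proof}
Write $N=T_1\times\cdots\times T_r$, where each $T_i$ is isomorphic to the simple group $T$. The group $H$ permutes these factors transitively. For every vertex $x$,
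\begin{equation}\label{eq:orbit}
m/d^4\le|N:N_x|\le m .
\end{equation}
Since $\Lambda$ is connected, the pointwise stabilizers in $N$ of the balls around $x$ form a normal series of $N_x$ whose factors embed in direct powers of $\sym(d)$. Hence every non-abelian simple section of $N_x$ is a section of $\sym(d)$, and so has a proper subgroup of index at most $d$.

\medskip
\noindent{\bf Case~1.} $\log|T|\le\sqrt{\log m}$.
\medskip

In this case $|T|^{16\log d}<m/d^4$. We may therefore assume that $r>16\log d$. Let $Y_i(x)$ be the last term of the derived series of $T_i\cap N_x$.

Let $y$ be a neighbour of $x$. The stabilizer of $y$ in $\prod_iY_i(x)$ has index at most $d$. By Lemma~\ref{product}, all but at most $2\log d$ of the perfect groups $Y_i(x)$ fix $y$, and these satisfy $Y_i(x)\le Y_i(y)$. By symmetry, $Y_i(x)=Y_i(y)$ for all but at most $4\log d$ indices $i$.

Partition the vertices according to the value of $Y_i$. The proportion of arcs that join different classes does not depend on $i$, so it is at most $4\log d/r<1/4$. By expansion, one class contains more than half of the vertices, and its complement has at most $16m\log d/r$ vertices. The value of $Y_i$ on the large class is normalized by $T_i$, so it is $1$ or $T_i$. The same alternative holds for every $i$. By double counting and transitivity, each vertex lies in the large class for all but at most $16\log d$ indices $i$.

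If the value is $T_i$, then $|N:N_x|\le|T|^{16\log d}$, contrary to \eqref{eq:orbit}. So the value is $1$. Apply Lemma~\ref{product} to $N_x\le N$. At least $r-16\log d$ of the resulting groups $D_i$ are solvable. Lemma~\ref{index}(iii) gives $|T|^{c(r-16\log d)}\le m^2$, whence $|N|\le m^{1+2/c}$.

\medskip
\noindent{\bf Case~2.} $\log|T|>\sqrt{\log m}$ and $T$ is of Lie type.
\medskip

By Proposition~\ref{cfsg}(iv), the composition factors of $N_x$ of Lie type have order at most $z$, where $\log z=O(\log^2d)=o(\sqrt{\log|T|})$. So the projection of $N_x$ to $T_i$ is a proper subgroup, and by Lemma~\ref{index}(ii) it has index at least $|T|^c$. Hence $|N|^c\le m$.

\medskip
\noindent{\bf Case~3.} $\log|T|>\sqrt{\log m}$ and $T=\alt(t)$.
\medskip

Here $t\ge(\log m)^{0.4}$, so $d=t^{O(1)}$. By Lemma~\ref{product}, at most $2\log m$ of the factors $T_i$ act non-trivially on any one orbit of $N$. Thus $r\le2d^4\log m=t^{O(1)}$.

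Let each $T_i$ act naturally on its own set of $t$ points. A \emph{part at $x$} is a maximal subset $\Delta$ of one of these sets with $|\Delta|\ge3$ and $\alt(\Delta)\le N_x$. The parts at $x$ are pairwise disjoint. Let $\theta$ be the largest size of a part, or $0$ if there is none. This number does not depend on $x$.

If $\theta<t^{1/6}$, apply Lemma~\ref{product} to $N_x\le N$. By Lemma~\ref{index}(i), each $D_i$ has order at most $t^{t/2}$, and hence index at least $|T|^{1/3}$. Thus $|N|\le m^6$. We now assume that $\theta\ge t^{1/6}$ and derive a contradiction.

Choose an absolute constant $u\ge5$ such that $rt\le\theta^{(u-1)/2}$. Let $\L$ be the set of all subgroups $\alt(\Delta)$ of the $T_i$ with $|\Delta|=u$. It is a single conjugacy class in $H$. Let $\L(x)$ be the set of its members that fix $x$.

\begin{claim}
If $y$ is a neighbour of $x$, then $|\L(x)\setminus\L(y)|=O(\theta^{u-1})$.
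\end{claim}
\begin{proof}[Proof of the claim]
The parts at $x$ of size at most $\sqrt\theta$ account for at most $rt\,\theta^{(u-1)/2}\le\theta^{u-1}$ members of $\L(x)$. Apply Lemma~\ref{product} to the stabilizer of $y$ in the product of the groups $\alt(\Delta)$, taken over the other parts. The product of the resulting indices is at most $d^2=t^{O(1)}$, and each index other than $1$ is at least $t^{1/12}$. So only $O(1)$ of these indices differ from $1$. By Proposition~\ref{cfsg}(vi), we can delete $O(1)$ points in total from these parts so that the alternating groups on the remaining sets fix $y$. Each deleted point lies in the support of at most $\theta^{u-1}$ members of $\L(x)$.
\end{proof}

Each member of $\L$ fixes the proportion $|\L(x)|/|\L|$ of the vertices. By the claim, the proportion of arcs that leave its set of fixed vertices is $O(\theta^{u-1})/|\L|$. Expansion now gives
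$$
\min\big(|\L(x)|,\ |\L\setminus\L(x)|\big)=O(\theta^{u-1}).
$$
Since $|\L(x)|\ge\binom\theta u$, we conclude that $|\L\setminus\L(x)|=O(t^{u-1})$.

Let $t-t_i$ be the size of a largest part at $x$ belonging to $T_i$, with $t_i=t$ if there is none. The number of $u$-subsets for $T_i$ that lie in no part is at least a positive constant times $t_it^{u-1}$. Indeed, if $t_i\le t/2$, take $u-1$ points in the largest part and one outside it. If $t_i>t/2$, then most $u$-subsets lie in no part. Hence $\sum_it_i=O(1)$, and so $|N:N_x|=t^{O(1)}$. Also $\alt(t-t_1)\le N_x$, which forces $t\le d+O(1)$. Therefore $|N:N_x|=d^{O(1)}$, contrary to \eqref{eq:orbit}.

By CFSG, the three cases are exhaustive when $m$ is large.
\end{proof}

We return to the random graph $\Sigma$ and make the following assumptions.

\begin{hypo}\label{hypo2}
$C\log n\le k\le(\log n)^{100}$ and \eqref{eq:bad} holds. Furthermore,
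\begin{quote}
$G\le\aut(\Sigma)$ contains $E$ as a maximal subgroup,\\[1ex]
$K$ is the core of $E$ in $G$, and $m$ is the number of its orbits on $\hat R$,\\[1ex]
$\tau=\lfloor k/1000\rfloor$, $g\in G_1$, and $s_i,s_i'\in S$ for $1\le i\le\tau$,\\[1ex]
$g$ maps $(s_i,1)$ to $(s_i',1)$, and the $2\tau$ elements $s_i,s_i'$ have distinct colours,\\[1ex]
$S_1$ is the union of the colours of $s_1',\ldots,s_\tau'$.
\end{quote}
\end{hypo}

These choices can be made whenever \eqref{eq:bad} holds. By Lemma~\ref{mobile}, some $g\in G_1$ recolours at least $k/120$ of the arcs $(1,\hat s)$. Each of the corresponding pairs of labels $(s,s')$ shares a colour with at most $7$ others, so $\tau$ of them can be selected greedily. Note that every $s_i$ lies in $S\setminus S_1$. By Proposition~\ref{colour}, $|E_1|\le8$ and $|E|\le16n$.

We distinguish two cases, according to whether $m$ exceeds $m_0=2^{(\log n)^{0.9}}$.

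\begin{lem}\label{L4}
The probability that Hypothesis~\ref{hypo2} can be satisfied with $m\le m_0$ is at most $n^{-2}$.
\end{lem}
\begin{proof}
Let $\alpha$ be the automorphism of $K$ induced by conjugation by $g$, so that
$$
(y^\kappa)^g=(y^g)^{\alpha(\kappa)}\qquad(y\in\hat R,\ \kappa\in K).
$$
Obtain $\Sigma'$ from $\Sigma$ by deleting every edge whose colour, or whose image's colour under $g$, lies in $S_1$. Since $K$ preserves colours and is normalized by $g$, the graph $\Sigma'$ is $K$-invariant. At most $4\tau\le d/20$ edges are deleted at each vertex. By \eqref{eq:expand}, at least $d|U|/5$ arcs of $\Sigma'$ leave every set $U$ of at most $n$ vertices. So passing from $U$ to its closed neighbourhood in $\Sigma'$ multiplies the size by at least $6/5$.

Each $K$-orbit has $2n/m$ vertices. Hence any two $K$-orbits are joined in $\Sigma'$ by a path of length at most $L$, where $L=O(\log m_0)$ is a fixed integer. Translating by $K$, we find for each $i$ a path of length at most $L$ in $\Sigma'$ from $1$ to a vertex $y$, and an element $\kappa\in K$, such that $y^\kappa=(s_i,1)$. Both this path and its image under $g$ start at $1$ and use only colours in $S\setminus S_1$. Moreover, $(s_i',1)=(y^g)^{\alpha(\kappa)}$.

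Define $F(S_0)$ to be the set of all $s'\in R$ such that $(s',1)=(y')^{\alpha(\kappa)}$ for some vertices $y,y'$ within distance $L$ of $1$ in $\cdc(\cay(R,S_0))$ and some $\kappa\in K$ with $y^\kappa\in\hat S_0$. For $S_0=S\setminus S_1$ this set contains every $s_i'$, and it has at most $16k(4k)^{2L}\le\sqrt n$ elements. So we have a predictor of size $\sqrt n$ that predicts $\tau$ colours.

This predictor depends only on the subgroup $K\le E$ and on $\alpha\in\aut(K)$, for which there are $2^{O(\log^2n)}$ choices. By Lemma~\ref{predict}, the probability in question is at most $2^{O(\log^2n)}n^{-\tau/3}$. This is at most $n^{-2}$ when $C$ is large.
\end{proof}

For the other case we introduce lists $\P_j$ that do not depend on $S$. Let $\P_j$ consist of the pairs $(\B,\pi)$, where $\B$ is an $E$-invariant partition of $\hat R$ into $j$ blocks, $\pi\in\sym(\B)$, and one of the following holds.
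\begin{enumerate}[{\rm (a)}]
\item $\pi$ is induced by an element of $E$.
\item $\B$ is the set of orbits of a subgroup $J\lhd E$, and $E/J$ acts faithfully on $\B$. Moreover, $\pi$ lies in a group $H\le\sym(\B)$ of order at most $8j^{C_1+1}$ in which $E/J$ is a core-free maximal subgroup.
\end{enumerate}

\begin{lem}\label{L5}
The probability that Hypothesis~\ref{hypo2} can be satisfied with $g$ inducing $\pi$ on $\B$, for some $j\ge k^3$ and some $(\B,\pi)\in\P_j$, is at most $n^{-2}$.
\end{lem}
\begin{proof}
We first show that $|\P_j|\le n^{C_2\log j}$ for an absolute constant $C_2$. The partition $\B$ consists of the cosets of a subgroup of index $j$ in $\hat R$. So Proposition~\ref{cfsg}(i) gives $n^{O(\log j)}$ pairs of type (a).

In (b) we have $|E:J|\le8j$, so there are $n^{O(\log j)}$ choices for $J$. The group $H$ acts faithfully and primitively on the cosets of $E/J$, with degree $j^{O(1)}$. By Proposition~\ref{cfsg}(ii), there are $2^{O(\log^2j)}$ possibilities for $H$ as an abstract group. Since $|H|=j^{O(1)}$, there are also $2^{O(\log^2j)}$ choices for each of the following: the embedding of $E/J$ in $H$, the stabilizer in $H$ of the block containing $1$, and the element $\pi$. As $E/J$ is transitive on $\B$, these data determine the permutation $\pi$. This proves the bound.

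For $(\B,\pi)\in\P_j$, let $F(S_0)$ be the set of all $s'$ such that $(s',1)$ lies in the image under $\pi$ of a block meeting $\hat S_0$. This defines a predictor of size $4kn/j$. If $g$ induces $\pi$, then $F(S\setminus S_1)$ contains every $s_i'$. By Lemma~\ref{predict}, the probability in question is at most
$$
\sum_{j=\lceil k^3\rceil}^{2n}n^{C_2\log j}\Big(\frac{24k^2}{\tau j}\Big)^\tau\le\sum_{j=\lceil k^3\rceil}^{2n}j^{\,C_2\log n-\tau/2}.
$$
This is at most $n^{-2}$ when $C$ is large.
\end{proof}

\begin{lem}\label{L6}
Assuming Hypothesis~\ref{hypo2}, suppose that $m>m_0$. Then $g$ induces $\pi$ on $\B$ for some $j\ge k^3$ and some $(\B,\pi)\in\P_j$.
\end{lem}
\begin{proof}
Let $M\lhd G$ with $M\not\le E$. Then $G=ME$, so $g$ permutes the orbits of $M$ in the same way as some element of $E$. If there are at least $k^3$ orbits, we obtain a pair of type (a). We may therefore assume that
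\begin{equation}\label{eq:few}
\text{every $M\lhd G$ with $M\not\le E$ has fewer than $k^3$ orbits.}
\end{equation}

Let $\B$ be the set of orbits of $K$. The kernel of the action of $G$ on $\B$ has $m>k^3$ orbits. By \eqref{eq:few} it lies in $E$, so it equals $K$. Thus $H=G/K$ acts faithfully on $\B$, and $\bar E=E/K$ is a core-free maximal subgroup of $H$, with $m\le|\bar E|\le8m$. Let $N$ be a minimal normal subgroup of $H$. Then $H=N\bar E$, and by \eqref{eq:few}, $N$ has fewer than $k^3$ orbits on $\B$.

Suppose that $N$ is an elementary abelian $q$-group. Its orbits have a common size, which is a power of $q$, divides $|\bar E|$, and exceeds $m/k^3$. So a Sylow $q$-subgroup of $\bar E$ has index at most $8k^3$. As $\bar E$ is maximal and core-free, it acts faithfully and irreducibly on $N$, and hence $O_q(\bar E)=1$. Proposition~\ref{cfsg}(iii) gives $m\le(8k^3)^3<m_0$, a contradiction.

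Thus $N$ is non-abelian. Let $\Lambda$ be the quotient multigraph on $\B$, in which the number of arcs from a block $U$ to a block $U'$ is the number of neighbours in $U'$ of a vertex of $U$. It is $d$-regular and $H$-invariant, and by \eqref{eq:expand} it has the expansion property required in Lemma~\ref{L3}. Also $d\le(\log m)^{120}$ and $k^3\le d^4$. By Lemma~\ref{L3}, $|N|\le m^{C_1}$, so $|H|\le8m^{C_1+1}$. Hence $\B$ and the permutation induced on it by $g$ form a pair of type (b) in $\P_m$.
\end{proof}

By Lemmas~\ref{L4}, \ref{L5} and~\ref{L6}, the event \eqref{eq:bad} has probability at most $2n^{-2}$ in case (iii). Together with Lemma~\ref{typical} and Sections~\ref{sec:proof1} and~\ref{sec:proof2}, this shows that $\aut(\Sigma)=E$ with probability at least $1-1/n$ in all three cases. Finally,
$$
E\le\aut(\G)\times\Z_2\le\aut(\Sigma),
$$
so $\aut(\Sigma)=E$ implies that $\G$ is stable and $\aut(\G)=A(R)$. This completes the proof of Theorem~\ref{main}.

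\begin{thebibliography}{99}
\bibitem{AKK} M. Ahanjideh, I. Kov\'acs and K. Kutnar, Stability of Rose Window graphs, J. Graph Theory (2024).
\bibitem{AR} N. Alon and Y. Roichman, Random Cayley graphs and expanders, Random Structures Algorithms 5 (1994), 271--284.
\bibitem{B} L. Babai, On the order of uniprimitive permutation groups, Ann. of Math. 113 (1981), 553--568.
\bibitem{BG} L. Babai and C. D. Godsil, On the automorphism groups of almost all Cayley graphs, European J. Combin. 3 (1982), 9--15.
\bibitem{BHMV} B. Bychawski, A. Hujdurovi\'c, \DJ. Mitrovi\'c and G. Verret, Asymptotical results on the automorphism groups of canonical double cover of graphs, arXiv:2610.30373.
\bibitem{BDS} D. P. Byrne, M. J. Donner and T. Q. Sibley, Groups of graphs of groups, Beitr. Algebra Geom. 54 (2013), 323--332.
\bibitem{Co} M. J. Collins, Modular analogues of Jordan's theorem for finite linear groups, J. Reine Angew. Math. 624 (2008), 143--171.
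\bibitem{DM} J. D. Dixon and B. Mortimer, Permutation Groups, Springer, New York, 1996.
\bibitem{DSV} E. Dobson, P. Spiga and G. Verret, Cayley graphs on abelian groups, Combinatorica 36 (2016), 371--393.
\bibitem{LR} Z. Landau and A. Russell, Random Cayley graphs are expanders: a simple proof of the Alon--Roichman theorem, Electron. J. Combin. 11 (2004), R62.
\bibitem{LS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, J. Algebra 32 (1974), 418--443.
\bibitem{LdS} P.-H. Leemann and M. de la Salle, Cayley graphs with few automorphisms, J. Algebraic Combin. 53 (2021), 1117--1146.
\bibitem{LPS} M. W. Liebeck, L. Pyber and A. Shalev, On a conjecture of G. E. Wall, J. Algebra 317 (2007), 184--197.
\bibitem{MSZ} D. Maru\v{s}i\v{c}, R. Scapellato and N. Zagaglia Salvi, A characterization of particular symmetric $(0,1)$ matrices, Linear Algebra Appl. 119 (1989), 153--162.
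\bibitem{MS} J. Morris and P. Spiga, Asymptotic enumeration of Cayley digraphs, Israel J. Math. 242 (2021), 401--459.
\bibitem{MSV} J. Morris, P. Spiga and G. Verret, Automorphisms of Cayley graphs on generalised dicyclic groups, European J. Combin. 43 (2015), 68--81.
\bibitem{PS} L. Pyber and A. Shalev, Asymptotic results for primitive permutation groups, J. Algebra 188 (1997), 103--124.
\bibitem{QXZ} Y.-L. Qin, B. Xia and S. Zhou, Canonical double covers of generalized Petersen graphs, and double generalized Petersen graphs, J. Graph Theory 97 (2021), 70--81.
\bibitem{T} J. A. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012), 389--434.
\bibitem{W} S. Wilson, Unexpected symmetries in unstable graphs, J. Combin. Theory Ser. B 98 (2008), 359--383.
\bibitem{WM} D. Witte Morris, Automorphisms of the canonical double cover of a toroidal grid, arXiv:2301.05396.
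\bibitem{XZZ} B. Xia, Z. Zhang and S. Zheng, Asymptotic stability of Cayley graphs on abelian groups, arXiv:2601.20214.
\bibitem{XZ} B. Xia and S. Zheng, Asymptotic enumeration of graphical regular representations, Proc. London Math. Soc. 127 (2023), 1424--1450.
\bibitem{Z} V. I. Zenkov, Intersections of nilpotent subgroups in finite groups, Fundam. Prikl. Mat. 2 (1996), 1--92.
\end{thebibliography}
\end{document}
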